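# Smooth time-changes of almost every nilflow are trivial or mixing of all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every nilflow on any compact nilmanifold, every smooth time-change is either smoothly trivial or mixing of all orders, with an explicit decay of correlations. For almost every three-dimensional Heisenberg nilflow the decay is polynomial. "Almost every" cannot be replaced by "Diophantine": we exhibit a Diophantine nilflow in dimension five none of whose smooth time-changes is weakly mixing.

## 1. Introduction

Let $G$ be a connected, simply connected nilpotent Lie group with Lie algebra $\mathfrak g$ and lower central series $G=G_1\supset G_2\supset\cdots$. Let $M=\Gamma\backslash G$ be a compact nilmanifold with Haar probability $\mu$. Each $X\in\mathfrak g$ generates a nilflow $\phi_t(x)=x\exp(tX)$. We consider only ergodic nilflows; these are minimal and uniquely ergodic [AGH]. Put
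$$S_Tf=\int_0^Tf\circ\phi_s\,ds,\qquad \sigma^2(f)=\lim_{T\to\infty}T^{-1}\|S_Tf\|_2^2 .$$
The limit exists when $X$ is Diophantine and $f$ is smooth with mean zero (§2).

Throughout, $\tau\in C^\infty(M)$ is positive and $\int\tau\,d\mu=1$. The *time-change* $h_t$ is the flow of $V=\tau^{-1}X$. It preserves $\mu_\tau=\tau\mu$. It is *smoothly trivial* if $\tau-1=Xu$ with $u$ smooth. It is *measurably trivial* if $S_t(\tau-1)=u\circ\phi_t-u$ for all $t$, on an invariant set of full measure, with $u$ measurable. We write $|F|_r$ for the $C^r$ norm, and
$$C_t(F,F')=\int (F\circ h_t)\,\overline{F'}\,d\mu_\tau-\int F\,d\mu_\tau\int\overline{F'}\,d\mu_\tau .$$

### Previous results

Avila, Forni, Ravotti and Ulcigrai [AFRU], extending [AFU] and [Ra], proved a dichotomy for every ergodic nilflow of step at least two. If $\tau$ belongs to a dense class of "trigonometric polynomials", then the time-change is measurably trivial or mixing. In general their theorem does not say which alternative occurs, and it gives no rate.

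More is known on three-dimensional Heisenberg nilmanifolds, where renormalization is available.

- For Diophantine $X$, measurable triviality implies smooth triviality [AFU].
- For almost every $X$, every nontrivial smooth time-change is *weakly* mixing [FK3].
- For nontrivial $\tau$ in a generic set, correlations decay polynomially if $X$ has bounded type. For almost every $X$ they are $O(t^{-1/(1+\log^\delta t)})$ for each $\delta>1/2$ [FK1].
- For $X$ of bounded type, nontrivial time-changes have Ratner's property, so the mixing ones are mixing of all orders [FK2].

Kanigowski and Ravotti [KR] gave a general criterion for multiple mixing and announced a plan to apply it to the time-changes of [AFU, Ra, AFRU]. A manuscript on multiple mixing in the Heisenberg case, which we have not seen, is cited in arXiv:2608.24929.

Four problems are posed in [AFRU, §1.4]. Compare Questions (a)–(d) of [AFU] and Question 2 of [KL].

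1. Is every measurably nontrivial smooth time-change mixing?
2. Describe the measurably trivial time-changes effectively in higher step.
3. Prove quantitative mixing under an arithmetic condition.
4. Prove mixing of all orders under similar or stronger assumptions.

### New results

We answer all four for almost every nilflow on every nilmanifold.

**Theorem A.** For every $M$ and Lebesgue almost every $X\in\mathfrak g$, the following holds for all $\tau$.

1. If $\sigma(\tau-1)=0$, the time-change is smoothly trivial.
2. If $\sigma(\tau-1)>0$, it is mixing of all orders. Moreover, there are $C,r$ such that for all smooth $F,F'$ and $t\ge16$,
$$|C_t(F,F')|\le C\,\frac{(\log\log t)^4}{\log t}\,|F|_r|F'|_r .$$

In particular, measurable triviality is equivalent to smooth triviality, and to the vanishing of all $X$-invariant distributions on $\tau-1$. If $G$ is nonabelian, case 2 holds for an open dense set of $\tau$.

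**Theorem B.** Let $G$ be nonabelian with $\dim G/G_2=2$. For almost every $X$ and every $G_3$-invariant $\tau$ with $\sigma(\tau-1)>0$, there are $C,c,r>0$ such that
$$|C_t(F,F')|\le Ct^{-c}|F|_r|F'|_r\qquad(t\ge1).$$

Thus *every* nontrivial smooth time-change of almost every three-dimensional Heisenberg nilflow mixes polynomially. This proves the polynomial decay conjectured in [AFU] for almost every frequency.

**Theorem C.** There is an explicit Diophantine nilflow on a five-dimensional Heisenberg nilmanifold all of whose smooth time-changes are measurably trivial. None is weakly mixing, although an open dense set of them is not smoothly trivial.

Diophantine nilflows equidistribute polynomially [GT]. Hence Theorem C also refutes the heuristic principle of [AFU] that polynomially equidistributing flows admit polynomially mixing smooth time-changes.

We do not obtain a polynomial rate in the generality of Theorem A, and we do not decide Problem 1 for every Diophantine $X$.

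### Method

The key idea of Forni and Kanigowski [FK2] is that, along every orbit and at every scale $N$, one soon meets a block of length $N$ on which the integral of a central derivative of $\tau$ has size $\sqrt N$. The cocycle identity turns such blocks into shear along the flow. They also use that a transverse displacement becomes a central one, growing linearly in time.

Their block estimate requires bounded type. We prove a statistical version on all nilmanifolds, using fourth moments averaged over $X$ (§3). Using it at many scales, we show that Cesàro-weighted ergodic integrals are rarely small (§4). A transverse derivative removes the weight, and the resulting shear gives mixing (§5).

Mixing by shearing goes back to Marcus [Ma], and we use an integration by parts in the spirit of [FU]. Obtaining extra invariance of limit joinings is an idea of Ratner and of Mozes [Mo].

## 2. Preliminaries

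Write $(f,f')$ for the inner product of $L^2(\mu)$, $R_g(x)=xg$, $e(s)=e^{2\pi is}$ and $\langle s\rangle=1+|s|$. The integer $r$ may increase from line to line.

### Levels and frequencies

Let $P_j$ denote averaging over the compact $G_j$-orbits. These projections are continuous on $C^\infty(M)$ and commute with $G$. Put
$$M_j=M/G_{j+1},\qquad \mathcal H_j=(P_{j+1}-P_j)C^\infty(M).$$
Every smooth $f$ is a finite orthogonal sum $\int f\,d\mu+\sum_jf_j$ with $f_j\in\mathcal H_j$.

The group $G_j$ acts on $M_j$ through a torus, and this action commutes with $G$. Its characters form the lattice $\Lambda_j$ of linear forms on $\mathfrak g_j/\mathfrak g_{j+1}$ that are integral on $\log(\Gamma\cap G_j)$. Say that $f\in\mathcal H_j$ has *frequency* $m\in\Lambda_j\setminus\{0\}$ if $Zf=2\pi i\,m(Z)f$ for all $Z\in\mathfrak g_j$. Every $f\in\mathcal H_j$ is an orthogonal sum of such functions $f^{(m)}$, and
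$$|f^{(m)}|_r\ll_{A,r}|m|^{-A}|f|_{r+A}.$$
Differentiation by elements of $\mathfrak g$ preserves levels and frequencies.

Call $X$ *Diophantine* if it belongs to one of the sets
$$\Omega=\{X:\ |X|\le\gamma^{-1},\ \ |n(X)|\ge\gamma|n|^{-\nu}\text{ for all }n\in\Lambda_1\setminus\{0\}\},\qquad \gamma^{-1},\nu\in\mathbb N .$$
Almost every $X$ is Diophantine. Until Corollary 5 we fix $\Omega$, and estimates are uniform in $X\in\Omega$.

Let $j\ge2$, and fix a basis of $\mathfrak g_{j-1}$ contained in $\log\Gamma$. For $m\in\Lambda_j\setminus\{0\}$ and $Y$ in this basis, the form $W\mapsto m([W,Y])$ belongs to $\Lambda_1$, as one sees by taking commutators in $\Gamma$. Its norm is $O(|m|)$. Since $[\mathfrak g,\mathfrak g_{j-1}]=\mathfrak g_j$, it is nonzero for some basis element $Y_m$. Hence
$$|m([X,Y_m])|\gg|m|^{-\nu}.\tag{1}$$
For $G_{j+1}$-invariant $f$ and $Y\in\mathfrak g_{j-1}$ we have
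$$Y(f\circ R_g)=(Yf-[\log g,Y]f)\circ R_g.\tag{2}$$

**Lemma 1.** Let $j\ge2$ and let $K\subset\mathfrak g$ be bounded. For every $A$ there is $r$ such that, whenever $f,f'\in\mathcal H_j$ and $\log g\in sX+K+\mathfrak g_2$,
$$|(f\circ R_g,f')|\ll\langle s\rangle^{-A}|f|_r|f'|_r .$$

*Proof.* Different frequencies are orthogonal. Suppose both functions have frequency $m$, and put $Y=Y_m$ and $\lambda=2\pi m([\log g,Y])$. By (2) and integration by parts,
$$i\lambda(f\circ R_g,f')=((Yf)\circ R_g,f')+(f\circ R_g,Yf').$$
By (1), $|\lambda|\ge c|s||m|^{-\nu}-C|m|$. This exceeds $|s|^{1/2}$ when $|s|$ is large and $|m|\le|s|^{1/(2\nu+4)}$. For these $m$, iterate the identity $2A$ times. The other frequencies are handled by the decay of the Fourier components. ∎

For $f\in\mathcal H_j$ with $j\ge2$, it follows that
$$\|S_Tf\|_2^2=T\sigma^2(f)+O(|f|_r^2),\qquad \sigma^2(f)=\int_{\mathbb R}(f\circ\phi_s,f)\,ds.\tag{3}$$
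On $\mathcal H_1$, Fourier series solve $Xu=f$ with a finite loss of derivatives. So for all smooth $f$ of mean zero and $T\ge1$,
$$\|S_Tf\|_2\ll T^{1/2}|f|_r,\qquad \Big\|\sup_{|s|\le T}|S_sf|\Big\|_2\ll T^{2/3}|f|_r.\tag{4}$$
The second bound follows from the first by summing squares over a grid of spacing $T^{2/3}$. Thus $\sigma$ is a continuous seminorm, and $\sigma^2$ is additive over levels and frequencies.

If $G$ is nonabelian, this seminorm is nonzero. Indeed, take $0\ne f\in\mathcal H_2$ of frequency $m$ and put $f_a=f\circ R_{\exp(aY_m)}$. Then
$$(f_a\circ\phi_s,f_a)=e\big(sa\,m([X,Y_m])\big)\,(f\circ\phi_s,f).$$
By (3) and uniqueness of Fourier transforms, $\sigma(f_a)>0$ for some $a$. The same is then true of the real or imaginary part of $f_a$. Consequently *the set of $\tau$ with $\sigma(\tau-1)>0$ is open and dense.* These $\tau$ are not smoothly trivial.

The next lemma is a form of the Flaminio–Forni theorem on the cohomological equation [FF]. We give a direct proof.

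**Lemma 2.** If $f$ is smooth with mean zero and $\sigma(f)=0$, then $f=Xu$ with $u$ smooth.

*Proof.* We may assume $f\in\mathcal H_j$ with $j\ge2$. The Hermitian form $\int_{\mathbb R}(f\circ\phi_s,f')\,ds$ on $\mathcal H_j$ is positive semidefinite. By Cauchy–Schwarz it vanishes for our $f$ and every $f'$. By Lemma 1 we can therefore define a distribution
$$u=-\int_0^\infty f\circ\phi_s\,ds=\int_{-\infty}^0f\circ\phi_s\,ds,$$
and $Xu=f$.

Let $\mathcal D$ be a product of elements of $\mathfrak g$. By nilpotency, $F_s=\mathcal D(f\circ\phi_s)$ is a finite sum $\sum_ls^l\,g_l\circ\phi_s$ with $g_l\in\mathcal H_j$. Let $\rho$ be a smooth probability density supported in a fixed compact neighbourhood of the identity. The operator $\rho*F=\int\rho(y)F\circ R_y\,dy$ is smoothing. Using both expressions for $u$,
$$\|\rho*\mathcal Du\|_2^2=-\int_0^\infty\!\!\int_{-\infty}^0(\rho*F_s,\rho*F_{s'})\,ds'\,ds .$$
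Apply Lemma 1 with $g=\exp(-s'X)\,y'^{-1}y\exp(sX)$. Since $s-s'=|s|+|s'|$, the right side is bounded independently of $\rho$. Letting $\rho$ tend to the Dirac mass gives $\mathcal Du\in L^2$. As $\mathcal D$ is arbitrary, $u$ is smooth. ∎

### Two standard facts

**(T1)** If $\tau=\tau'+Xu$ with $u$ smooth, the two time-changes are smoothly conjugate. The conjugacy is $x\mapsto h'_{u(x)}(x)$, with inverse $x\mapsto h_{-u(x)}(x)$. It carries $\mu_\tau$ to $\mu_{\tau'}$ by unique ergodicity.

**(T2)** A measurably trivial time-change is not weakly mixing. If $\chi$ is a nontrivial character of the torus $M_1$, then $X\chi=i\theta\chi$ with $\theta\ne0$, and $\chi e^{i\theta u}$ is an eigenfunction of $h_t$ with eigenvalue $e^{i\theta t}$.

## 3. Fourth moments

Fix $j\ge2$. In this section, for functions of given frequencies, $\lesssim$ denotes an inequality up to a constant, a fixed power of the norms of the frequencies, and a $C^r$ norm for each occurrence of a function. Such estimates can be summed over frequencies.

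**Lemma 3.** For each $m\in\Lambda_j\setminus\{0\}$ there is a bounded, compactly supported function $\psi\ge1_\Omega$ on $\mathfrak g$ with the following property. For $f_1,\dots,f_4\in\mathcal H_j$ of frequency $m$, put
$$\Phi(x,X)=f_1(xe^{s_1X})\,\overline{f_2(xe^{s_2X})\,f_3(xe^{s_3X})}\,f_4(xe^{s_4X}).$$
Then
$$\Big|\iint\psi\,\Phi\,d\mu\,dX\Big|\lesssim\langle s_1-s_2-s_3+s_4\rangle^{-2}\big(\langle s_2-s_1\rangle^{-2}+\langle s_3-s_1\rangle^{-2}\big).$$

*Proof.* Put $Y=Y_m$ and $\lambda(X)=2\pi m([X,Y])$. Let $\psi$ be a fixed smooth cutoff multiplied by the indicator of $\{|\lambda|\ge c|m|^{-\nu}\}$. By (1) we can arrange $\psi\ge1_\Omega$. Let $\partial$ denote differentiation of the variable $X$ in the direction $Y$. Since $\lambda(X+aY)=\lambda(X)$, the indicator and all powers of $\lambda$ are constants for $\partial$.

By invariance of $\mu$ we may take $(s_1,s_2,s_3,s_4)=(0,a,b,a+b+p)$. Put
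$$q=s_4^2-a^2-b^2,\qquad S=1+|a|+|b|+|p|.$$
Let $\Phi_l$ be $\Phi$ with $f_l$ replaced by $Yf_l$. The left logarithmic derivative of $e^{sX}$ under $\partial$ is $sY-\frac{s^2}2[X,Y]$ modulo $\mathfrak g_{j+1}$. This and (2) give
$$Y\Phi=-i\lambda p\,\Phi+\sum_l\Phi_l,\qquad \partial\Phi=-\tfrac i2\lambda q\,\Phi+\sum_ls_l\Phi_l .$$
If $|p|\ge1$, integrate by parts four times in $x$ using the first identity. If $|q|\ge S$, integrate by parts twice in $X$ using the second. The integral is therefore $\lesssim\langle p\rangle^{-4}\langle q/S\rangle^{-2}$.

Finally, $|q-2ab|\le2|p|S$. If $\min(|a|,|b|)\ge1+|p|$, then $|ab|/S\ge\min(|a|,|b|)/3$. So in all cases $\langle\min(|a|,|b|)\rangle\ll\langle p\rangle\langle q/S\rangle$, which proves the lemma. ∎

For $f,f'\in\mathcal H_j$ and $1\le N\le L$, define
$$Q=Q_N(f,f')=N^{-1}S_Nf\cdot\overline{S_Nf'},\qquad \Delta_{N,L}(f,f')=L^{-1}S_LQ-\int Q\,d\mu .$$

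**Proposition 4.** There are $c,r>0$ such that
$$\int_\Omega\Big(\|Q_N(f,f')\|_2^2+(L/N)^c\,\|\Delta_{N,L}(f,f')\|_2^2\Big)dX\ll|f|_r^2|f'|_r^2 .$$

*Proof.* By Minkowski's inequality in $L^2(\Omega\times M)$, it suffices to prove the bound $\lesssim1$ when $f,f'$ have frequencies $m,m'$.

Integrating Lemma 3 over $[0,N]^4$ gives $\int_\Omega\|S_Nf\|_4^4\,dX\lesssim N^2$, and likewise for $f'$. Cauchy–Schwarz gives the bound for $Q$. For $\Delta$ there are two cases.

*Case $m=m'$.* Let $H\ge1$. Split the double integral defining $Q$ into the part $Q'$ where the two times differ by at most $H$, and the remainder $Q''$.

The function $Q'$ is a superposition, of total mass at most $2H$, of time translates of functions $f\cdot\overline{f'\circ\phi_a}$ with $|a|\le H$. Their $C^r$ norms grow polynomially in $H$. By (4), for some constant $C$,
$$\Big\|L^{-1}S_LQ'-\int Q'd\mu\Big\|_2^2\lesssim H^C/L .$$

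For $Q''$, subtracting the mean can only decrease the norm. Expand $\int\psi\,\|L^{-1}S_LQ''\|_2^2\,dX$ and apply Lemma 3. The result is
$$\lesssim\frac1{L^2N^2}\int\langle s_1-s_2-s_3+s_4\rangle^{-2}\big(\langle s_2-s_1\rangle^{-2}+\langle t'-t+s_3-s_1\rangle^{-2}\big)\,ds\,dt\,dt',$$
where $t,t'\in[0,L]$, $s\in[0,N]^4$ and $|s_2-s_1|>H$. Integrate first in $s_4$. Then integrate the first term in $s_2$ and the second in $t'$. This gives $\lesssim H^{-1}+N/L$. Choose $H=L^c$ with $c=1/(C+1)$.

*Case $m\ne m'$.* Here $\int Q\,d\mu=0$. Put $Y=Y_{m-m'}$, $\lambda=2\pi m([X,Y])$ and $\lambda'=2\pi m'([X,Y])$. The correlation $(Q\circ\phi_t,Q)$ is $N^{-2}$ times an integral over $[0,N]^4\times M$ of a fourfold product $\Phi$. As in Lemma 3, $Y\Phi=-iP\Phi+\sum_l\Phi_l$, where now
$$P=(\lambda-\lambda')t+O\big((|m|+|m'|)N\big).$$
Let $K=C(|m|+|m'|)^{\nu+1}$ with $C$ large. By (1), $|P|\ge|t|/K$ when $|t|\ge KN$. For such $t$, four integrations by parts give $|(Q\circ\phi_t,Q)|\lesssim N^2|t|^{-4}$. For the other $t$ use the bound $\|Q\|_2^2$. Since
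$$\|\Delta\|_2^2\le L^{-1}\int_{-L}^L|(Q\circ\phi_t,Q)|\,dt,$$
we obtain $\int_\Omega\|\Delta\|_2^2\,dX\lesssim N/L$. ∎

Put $N_i=\exp(i\log^2i)$ for $i\ge2$. Then $N_i/N_{i+1}=O(i^{-A})$ for every $A$.

**Corollary 5.** Almost every $X$ has the following property. For every $j\ge2$ and every real $g\in\mathcal H_j$, the functions $Q_i=(S_{N_i}g)^2/N_i$ satisfy
$$\sum_{i\le n}\|Q_i\|_2^2\ll n\log^2n,\qquad \big\|N_{i+1}^{-1}S_{N_{i+1}}Q_i-\sigma^2(g)\big\|_2\ll_Ai^{-A}\quad\text{for all }A.\tag{5}$$
The constants may depend on $X$ and $g$.

*Proof.* The Laplacian formed from a basis of $\mathfrak g$ commutes with the $P_j$. Choose an orthonormal eigenbasis $(e_a)_{a\ge1}$, ordered by eigenvalue and adapted to the levels. By Weyl's law and elliptic regularity, $|e_a|_r$ grows polynomially in $a$, and the coefficients of a smooth function decay faster than any power of $a$. Define
$$B_i(X)=\sum_{e_a,e_b\in\mathcal H_j}(ab)^{-C}\Big(\|Q_{N_i}(e_a,e_b)\|_2^2+(N_{i+1}/N_i)^c\|\Delta_{N_i,N_{i+1}}(e_a,e_b)\|_2^2\Big).$$
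For large $C$, Proposition 4 gives $\int_\Omega B_i\,dX\ll1$. Hence $\sum_iB_i/(i\log^2i)<\infty$ almost everywhere on $\Omega$, and then $\sum_{i\le n}B_i\ll n\log^2n$.

By sesquilinearity and Cauchy–Schwarz, the expression in parentheses evaluated at $(g,g)$ is $O_g(B_i)$. Together with (3), this gives (5). Take the union over the countably many $\Omega$. ∎

Call $X$ *good* if it is Diophantine and has this property. From now on constants may depend on $X$, $g$ and $\tau$.

## 4. Cesàro integrals are rarely small

For smooth $g$ of mean zero, let
$$J=J_Tg=\int_0^T(1-s/T)\,g\circ\phi_s\,ds .$$
Then $XJ=-g+T^{-1}S_Tg$. So for $t\ge0$,
$$J\circ\phi_t-J=-S_tg+\mathcal E_t,\qquad \Big\|\sup_{0\le s\le t}|\mathcal E_s|\Big\|_2\le\frac tT\|S_Tg\|_2\ll tT^{-1/2}.\tag{6}$$
Thus $-J$ is an approximate transfer function for $g$ at all scales well below $T$.

**Proposition 6.** Let $X$ be good, $j\ge2$, and $g\in\mathcal H_j$ real with $\sigma=\sigma(g)>0$. For $0<\varepsilon<1/10$ and large $T$,
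$$\mu\{|J_Tg|\le T^{1/2-\varepsilon}\}\ll_\varepsilon\frac{(\log\log T)^4}{\log T}.$$

*Proof.* Let $n$ be the largest index with $N_n\le T$, so that $n\asymp\log T/(\log\log T)^2$. Put $n_0=\lceil(1-\varepsilon)n\rceil$. For large $T$ we have $N_{n_0}\ge T^{1-2\varepsilon}$. Define the nondecreasing sequence
$$\eta_i=\mu\{|J|\le N_i^{1/2}\}.$$
It suffices to prove $\eta_{n_0}\ll(\log^2n)/n$, so we may assume $\eta_{n_0}\ge1/n$. Call a quantity *negligible* if it is $O(n^{-A})$ for every $A$.

By (5), if $B=C\log^2n$ with $C$ large, at least half of the indices $n_0<i<n$ satisfy $\|Q_i\|_2^2\le B$. Fix such an $i$ and put
$$N=N_i,\quad L=N_{i+1},\quad E=\{|J|\le N_{i-1}^{1/2}\},\quad \eta=\mu(E)=\eta_{i-1},\quad w=\frac1L\int_0^L1_E\circ\phi_{-t}\,dt .$$
Then $0\le w\le1$ and $\int w\,d\mu=\eta$. By (5),
$$\int wQ_i\,d\mu=\int_EL^{-1}S_LQ_i\,d\mu\ge\sigma^2\eta/2 .$$
Let $U=\{Q_i\ge\sigma^2/4\}$. Then $\int_UwQ_i\,d\mu\ge\sigma^2\eta/4$, and Cauchy–Schwarz gives
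$$\int_Uw\,d\mu\gg\eta^2/B.\tag{7}$$

We discard two sets of negligible $w\mu$-measure from $U$.

First, by (6), the set $\{|\mathcal E_N|>\sigma N^{1/2}/4\}$ has measure $O(N/T)$, which is negligible. On the rest of $U$,
$$|J\circ\phi_N-J|\ge\sigma N^{1/2}/4>2N_{i-1}^{1/2}.$$

Second, (4) and (6) give $\|J\circ\phi_t-J\|_2^2\ll L$ for $0\le t\le2L$. By the definition of $w$ and Chebyshev's inequality, the set where $|J|$ or $|J\circ\phi_N|$ exceeds $N_{i+2}^{1/2}$ has $w\mu$-measure $O(N_{i+1}/N_{i+2})$. This is also negligible.

For each remaining $x\in U$, one of $x$ and $\phi_Nx$ lies in $\{N_{i-1}^{1/2}<|J|\le N_{i+2}^{1/2}\}$. By (7),
$$\eta_{i+2}-\eta_{i-1}\gg\eta_{i-1}^2/B,\qquad\text{and hence}\qquad \frac1{\eta_{i-1}}-\frac1{\eta_{i+2}}\gg\frac1B .$$
Summing over the chosen indices gives $3/\eta_{n_0}\gg n/B$. ∎

## 5. From shear to mixing of all orders

**Proposition 7.** Let $X$ be Diophantine, let $j\ge2$, and let $\tau$ be $G_{j+1}$-invariant. Let $Y\in\mathfrak g_{j-1}$ and $Z=[X,Y]$. Suppose that, for large $T$,
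$$\mu\{|J_T(Z^2\tau)|\le T^{0.495}\}\ll\delta(T),\qquad\text{where } T^{-1/50}\le\delta(T)\to0 .$$
Then $h_t$ is mixing of all orders on $M$, and $|C_t(F,F')|\ll\delta(t)|F|_r|F'|_r$ for large $t$.

*Proof.* In Steps 1–3 we work on $M_j$, where $Z$ commutes with $G$.

**Step 1: removing the weight.** Put $g=Z\tau$, $\Sigma=S_Tg$ and $W=Z+Y/T$. By (2), for every smooth $f$ on $M_j$,
$$W(f\circ\phi_s)=\big((1-s/T)Zf+T^{-1}Yf\big)\circ\phi_s .$$
Therefore
$$W\Sigma=J_T(Z^2\tau)+O(1),\qquad W^2\Sigma=\int_0^T(1-s/T)^2(Z^2g)\circ\phi_s\,ds+O(1).$$
By (4) and partial integration in $s$, $\|W^2\Sigma\|_2\ll T^{1/2}$. For $a>0$, integration by parts on $M_j$ gives
$$\int\frac{(W\Sigma)^2}{a^2+\Sigma^2}\,d\mu=-\frac1a\int\arctan(\Sigma/a)\,W^2\Sigma\,d\mu\ll\frac{T^{1/2}}a .$$
Hence $\mu\{|\Sigma|\le a,\ |W\Sigma|\ge b\}\ll aT^{1/2}/b^2$. Taking $a=T^{0.46}$ and $b=T^{0.49}$, we get
$$\mu\{|S_T(Z\tau)|\le T^{0.46}\}\ll\delta(T).\tag{8}$$

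**Step 2: the shear.** Write $h_t(x)=\phi_{\zeta}(x)$, where $\zeta=\zeta(x,t)$ is defined by $S_\zeta\tau(x)=t$. Then $\zeta\ll t$ and $|\zeta-t|\ll|S_t(\tau-1)|$. Put
$$D_t=S_\zeta(Z\tau)=\int_0^t(Z\tau/\tau)\circ h_s\,ds .$$
Implicit differentiation gives $Z\zeta=-D_t/(\tau\circ h_t)$. Consequently
$$Z(F\circ h_t)=(ZF)\circ h_t-D_t\,(VF)\circ h_t,\tag{9}$$
and $ZD_t=S_\zeta(Z^2\tau)-D_t\,(Z\tau/\tau)\circ h_t$. By (4) and the integral formula for $D_t$, for $t\ge1$,
$$\|ZD_t\|_2\ll t^{2/3},\qquad |VD_t|\ll1.\tag{10}$$

Outside a set of measure $O(t^{-0.1})$ we have $|\zeta-t|\le t^{0.55}$. There,
$$|D_t-S_t(Z\tau)|\le\sup_{|s|\le t^{0.55}}|S_s(Z\tau)|\circ\phi_t .$$
By (4) the right side has $L^2$ norm $O(t^{11/30})$. So it is at most $t^{0.42}$ outside a set of measure $O(t^{-0.1})$. With (8), this proves
$$\mu\{|D_t|\le t^{0.45}\}\ll\delta(t).\tag{11}$$

**Step 3: correlations on $M_j$.** Assume $\int F\,d\mu_\tau=0$ and $|F|_r,|F'|_r\le1$. Let $K=t^{1/15}$ and write
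$$F=\frac1K\int_0^KF\circ h_s\,ds+VU,\qquad U=-\int_0^K(1-s/K)F\circ h_s\,ds .$$
The first term equals $K^{-1}S_{\zeta(\cdot,K)}(\tau F)$. By (4) its $L^2$ norm is $O(K^{-1/3})=O(\delta(t))$. Also $|U|\ll K$ and $|VU|\ll1$, and (9) gives $|ZU|\ll K^2$.

Put $R=t^{0.4}$ and $w=D_t/(R^2+D_t^2)$. By (10) and (11),
$$|w|\le R^{-1},\qquad\|Zw\|_1\le R^{-2}\|ZD_t\|_1\ll t^{-2/15},\qquad\|1-wD_t\|_1\ll\delta(t).$$
Using (9) and then integrating by parts along $Z$,
$$\begin{aligned}\int(VU)\circ h_t\,\overline{F'}\,d\mu_\tau&=\int w\big[(ZU)\circ h_t-Z(U\circ h_t)\big]\overline{F'}\tau\,d\mu+O(\delta(t))\\&=O\big(K^2/R+Kt^{-2/15}+\delta(t)\big)=O(\delta(t)).\end{aligned}$$

**Step 4: the higher levels.** This step is a version of the "wrapping in the fibres" of [AFRU]. For $l>j$, the function $\tau$ is $G_l$-invariant. So $C^\infty(M_j)$ and the frequency subspaces of the $\mathcal H_l$, $l>j$, are $h_t$-invariant and mutually orthogonal in $L^2(\mu_\tau)$.

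Let $F,F'\in\mathcal H_l$ have frequency $m$. Put $Y'=Y_m$ and $\lambda=2\pi m([X,Y'])$. Since $[X,Y']\tau=0$, differentiation as in Step 2 gives
$$Y'(F\circ h_t)=(Y'F)\circ h_t-i\lambda\zeta\,F\circ h_t-S_\zeta(Y'\tau)\,(VF)\circ h_t .$$
Integrate against $\overline{F'}\tau$. By (4), both $\zeta-t$ and $S_\zeta(Y'\tau)$ have $L^2$ norm $O(t^{2/3})$. With (1), this yields
$$|C_t(F,F')|\ll|m|^\nu t^{-1/3}|F|_1|F'|_1 .$$
Summing over $m$ and $l$ proves the correlation bound on $M$. In particular, $h_t$ is mixing.

**Step 5: all orders.** We first work on $M_j$. We show by induction on $k$ that the law of $(x,h_{t_1}x,\dots,h_{t_k}x)$ under $\mu_\tau$ tends to the product measure when all gaps in $0=t_0<t_1<\dots<t_k$ tend to infinity. The case $k=1$ is Step 3.

Put
$$R=t_k^{0.4},\qquad \mathbf D=(D_{t_1},\dots,D_{t_k}),\qquad w=(R^2+|\mathbf D|^2)^{-1/2},\qquad v=w\mathbf D .$$
The map $v$ takes values in the closed unit ball $\mathbb B$ of $\mathbb R^k$. By (11), $|v|\to1$ in measure. By (10),
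$$\|w\|_\infty+\|Vv\|_\infty\ll R^{-1}\to0,\qquad\|Zw\|_1+\|wZv\|_1\ll R^{-2}t_k^{2/3}\to0 .$$
Let $\rho$ be any limit point of the laws of
$$\Psi(x)=(x,h_{t_1}x,\dots,h_{t_k}x,v(x))\in M_j^{k+1}\times\mathbb B .$$
Let $V_i$ denote $V$ acting on coordinate $i$, and let $\Phi$ be a smooth test function. The identity $\int V(\Phi\circ\Psi)\,d\mu_\tau=0$ gives in the limit
$$\int\sum_{i=0}^kV_i\Phi\,d\rho=0 .$$
Also
$$\int wZ(\Phi\circ\Psi)\,d\mu_\tau=-\int(\Phi\circ\Psi)\,Z(w\tau)\,d\mu\to0,$$
and by (9) this gives
$$\int\sum_{i=1}^kv_iV_i\Phi\,d\rho=0 .$$

So $\rho$ is invariant under the flows of these two vector fields. Both flows fix $v$. Disintegrate $\rho$ over $v$ and put $v_0=0$. Almost surely $|v|=1$, and the conditional measure $\rho_v$ is invariant under the diagonal flow and under $(x_i)\mapsto(h_{v_is}x_i)$.

By induction, the marginal of $\rho$ on any proper subset of the coordinates $0,\dots,k$ is the product measure. That measure is ergodic for the diagonal flow. Hence almost every $\rho_v$ has the same marginal.

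Let $I=\{i:v_i=0\}$. Both $I$ and its complement are nonempty and proper. The second flow acts trivially on the coordinates in $I$, and ergodically on the product measure in the others. An identity is disjoint from an ergodic flow, so $\rho_v$ is the product measure. This completes the induction.

To pass to $M$, we use Rudolph's theorem [Ru]: *a weakly mixing isometric extension of a $k$-fold mixing transformation is $k$-fold mixing.* For $l>j$, the map $h_1$ on $M_l$ is a torus extension of $h_1$ on $M_{l-1}$, and it is mixing by Step 4. Hence $h_1$ is mixing of all orders on $M$. So is the flow, because $\{F\circ h_s:0\le s\le1\}$ is compact in $C(M)$ for continuous $F$. ∎

## 6. Proof of Theorem A

Let $X$ be good. Part 1 is Lemma 2.

Suppose $\sigma(\tau-1)>0$, and let $j\ge2$ be the largest level with $\sigma(\tau_j)>0$. By Lemma 2, $\tau-P_{j+1}\tau$ is a smooth coboundary. By (T1) we may replace $\tau$ by the positive function $P_{j+1}\tau$.

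Choose $m$ with $\sigma(\tau_j^{(m)})>0$, and put $Y=Y_m$ and $Z=[X,Y]$. Then $g=Z^2\tau$ is a real element of $\mathcal H_j$, and
$$\sigma(g)\ge(2\pi m(Z))^2\,\sigma(\tau_j^{(m)})>0 .$$
Proposition 6 with $\varepsilon=1/200$, followed by Proposition 7, proves part 2.

By (T2), a measurably trivial time-change must fall under part 1. Invariant distributions vanish on smooth coboundaries. Conversely, for $j\ge2$ the invariant distribution $f\mapsto\int_{\mathbb R}(f\circ\phi_s,\tau_j)\,ds$ takes the value $\sigma^2(\tau_j)$ at $\tau-1$. This gives the stated equivalences. Openness and density were proved in §2. ∎

## 7. Proof of Theorem B

Given an integral symplectic form $\omega$ on $\mathbb R^{2d}$, consider the Heisenberg group $\mathbb R^{2d}\times\mathbb R$ and its lattice,
$$(y,z)(y',z')=(y+y',\,z+z'+\omega(y,y')),\qquad\Gamma=\mathbb Z^{2d+1}.\tag{12}$$
These are exponential coordinates. Let $Z$ be the unit central vector.

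In Theorem B, $M_2$ is a three-dimensional Heisenberg nilmanifold. By the argument of §6 with $j=2$, it suffices to prove the following on $M_2$.

**Proposition 8.** For almost every $X$, every real $g\in\mathcal H_2$ with $\sigma=\sigma(g)>0$, and every $0<\varepsilon<1/10$, there is $c>0$ such that
$$\mu\{|J_Tg|\le T^{1/2-\varepsilon}\}\ll T^{-c}.$$

*Proof.* After passing to a finite cover, we may use the model (12) with $d=1$ and $\omega=\det$. The group $SL_2(\mathbb Z)$ acts on it by the automorphisms $(y,z)\mapsto(\gamma y,z)$. After applying $\pm\mathrm{Id}$, rescaling time and conjugating by a right translation, we may assume $X=(1,\alpha,0)$. Put $Y=(0,1,0)$.

Let $\mathfrak f(L)\in SL_2(\mathbb Z)\backslash SL_2(\mathbb R)$ be the class of the frame $(LX,Y/L)$. For almost every $\alpha$, the geodesic $s\mapsto\mathfrak f(e^s)$ equidistributes as $s\to\infty$. This follows from the ergodic theorem, since forward equidistribution depends only on the forward endpoint. Fix such an $\alpha$.

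*Upper bound.* Let $\mathcal K$ be compact, $f\in\mathcal H_2$, $L\ge1$ and $\mathfrak f(L)\in\mathcal K$. We claim that
$$\sup_{|t|\le L}\|S_tf\|_\infty\ll_{\mathcal K,f}L^{1/2}.\tag{13}$$
We use the classical estimate [FJK, Theorem 6]: if $|\theta-a/q|\le q^{-2}$ with $\gcd(a,q)=1$, then uniformly in $\beta$,
$$\Big|\sum_{k\le K}e(\theta k^2+\beta k)\Big|\ll Kq^{-1/2}+q^{1/2}.$$

By compactness there is $c_0\in(0,1)$ such that $\operatorname{dist}(k\alpha,\mathbb Z)\ge c_0/L$ for $0<|k|\le c_0L$. For an integer $m\ne0$, Dirichlet's theorem gives coprime $a,q$ with $q\le L/c_0$ and $|qm\alpha-a|<c_0/L$. Necessarily $q|m|>c_0L$. So quadratic sums of length at most $L$ with leading coefficient $m\alpha$ are $O((|m|L)^{1/2})$.

The flow returns to the torus $\{(0,y,z)\}$ at integer times, and
$$\phi_k(0,y,z)=(0,\ y+k\alpha,\ z-2ky-k^2\alpha).$$
On this torus $S_1f$ is smooth and has zero average in $z$. Expanding it in a Fourier series proves (13).

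*Large blocks on every orbit.* This is the block argument of [FK2, §5], localized to one scale. Let $(X_0,Y_0)$ be an eigenframe of determinant one for a hyperbolic matrix in $SL_2(\mathbb Z)$. Its geodesic is closed, and the nilflow of $X_0$ is minimal. Let $\mathcal K$ be a compact neighbourhood of this geodesic.

Suppose $0<\kappa<1$, $N$ is large, and $\mathfrak f(N),\mathfrak f(\kappa N)\in\mathcal K$. By (2), (13) and partial integration, the derivatives of $S_Ng$ along $Z$ and $Y/N$ are uniformly $O(N^{1/2})$. By (13) and the cocycle identity,
$$|S_Ng\circ\phi_t-S_Ng|\ll(\kappa N)^{1/2}\qquad(0\le t\le\kappa N).$$
These constants do not depend on $\kappa$. By (3), there is $x_*$ with $|S_Ng(x_*)|\ge\sigma N^{1/2}/2$. We can therefore fix $\kappa$, independent of $N$, so small that $|S_Ng|\ge\sigma N^{1/2}/4$ at all points
$$\phi_t\big(x_*\exp(aY/N+bZ)\big),\qquad|a|,|b|<\kappa,\quad0\le t\le\kappa N .$$

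By minimality and compactness, there is $D$ with the following property for all frames $(X',Y')$ close to $(X_0,Y_0)$. Every $X'$-orbit segment of length $D$ meets every transversal $\{x'\exp(aY'+bZ):|a|,|b|<\kappa\}$. This property is preserved by $SL_2(\mathbb Z)$.

Hence there is a nonempty open set $\mathcal U\subset\mathcal K$ such that, for large $N$ with $\mathfrak f(N)\in\mathcal U$ and for every $x$,
$$\operatorname{Leb}\{t\in[0,(D+1)N]:\ |S_Ng(\phi_tx)|\ge\sigma N^{1/2}/4\}\ge\kappa N.\tag{14}$$

*Iteration over scales.* Let $J=J_Tg$ and $\eta(R)=\mu\{|J|\le R\}$. Take $N\in[T^{1-\varepsilon},T^{1-\varepsilon/2}]$ with $\mathfrak f(N)\in\mathcal U$, and put $R=\sigma N^{1/2}/32$. For large $T$ we have $R\ge T^{1/2-\varepsilon}$.

By (6), outside a set of measure $O(T^{-\varepsilon/2})$ we have $|\mathcal E_t|\le2R$ for all $t\in[0,(D+2)N]$. Let $x$ lie outside that set, with $|J(x)|\le R$. By (13), $|J(\phi_tx)|\le C_1R$ throughout this time interval, for a constant $C_1$. For the times in (14),
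$$|J(\phi_{t+N}x)-J(\phi_tx)|\ge4R .$$
So the orbit segment spends time at least $\kappa N/2$ in $\{R<|J|\le C_1R\}$. Integrating in $x$ gives
$$\eta(C_1R)-\eta(R)\ge\frac\kappa{2D+4}\big(\eta(R)-O(T^{-\varepsilon/2})\big).$$

If $\eta(T^{1/2-\varepsilon})\le T^{-\varepsilon/4}$, we are done. Otherwise $\eta(C_1R)\ge(1+c_1)\eta(R)$ at each such scale, with $c_1>0$ fixed. By equidistribution we can choose $\gg\log T$ such scales $N$ whose successive ratios exceed $C_1^2$. Since $\eta\le1$, the proposition follows. ∎

## 8. Proof of Theorem C

Use the model (12) with $d=2$ and
$$\omega(y,y')=y_0y_3'-y_3y_0'+y_1y_2'-y_2y_1'.$$

**The vector.** Put $\epsilon_n=2^{-10^n}$ and $q_n=\epsilon_n^{-2}$, so that $q_{n+1}=q_n^{10}$. Define $\xi_n=(1,a_n,b_n,c_n)$ by $\xi_0=(1,0,0,0)$ and
$$\xi_n=\xi_{n-1}+\epsilon_n\cdot\begin{cases}(0,1,0,b_{n-1}),&n\text{ odd},\\(0,0,1,-a_{n-1}),&n\text{ even}.\end{cases}$$
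Let $\xi=\lim\xi_n$ and $X=(\xi,0)$. Directly from the definition,
$$q_n\xi_n\in\mathbb Z^4,\qquad|\xi-\xi_n|\ll q_n^{-5},\qquad\omega(\xi_n,\xi_{n+1})=0,\qquad\omega(\xi_n,\xi_{n+2})=\pm\epsilon_{n+1}\epsilon_{n+2}.$$

**It is Diophantine.** The Pfaffian of $\omega$ on $\xi_n,\dots,\xi_{n+3}$ equals $-\omega(\xi_n,\xi_{n+2})\,\omega(\xi_{n+1},\xi_{n+3})\ne0$. So these four vectors are linearly independent.

Fix a large $n_1$. Given $k\in\mathbb Z^4\setminus\{0\}$, let $n\ge n_1$ be minimal with $|k|\le q_n$. Some $i\in[n,n+3]$ satisfies $k\cdot\xi_i\ne0$, and then
$$|k\cdot\xi|\ge q_i^{-1}-O(q_i^{-4})\ge(2q_{n+3})^{-1}\gg|k|^{-10^4}.$$

**Every smooth function of mean zero is a measurable coboundary.** Functions in $\mathcal H_1$ are smooth coboundaries, so let $f\in\mathcal H_2$. Choose a smooth $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$u_T=-\int_0^\infty\chi(s/T)\,f\circ\phi_s\,ds .$$
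By unique ergodicity,
$$Xu_T=f+T^{-1}\int\chi'(s/T)f\circ\phi_s\,ds\longrightarrow f\quad\text{uniformly}.$$
It therefore suffices to prove that $u_{2^k}$ converges almost everywhere. The set of convergence is then invariant, and the limit $u$ satisfies $u\circ\phi_t-u=S_tf$ on it.

We have
$$u_T-u_{2T}=\int_{\mathbb R}\psi(s/T)f\circ\phi_s\,ds,$$
where $\psi(s)=\chi(s/2)-\chi(s)$ is supported in $[1,4]$. Choose $n$ with $q_n^2\le T<q_{n+1}^2=q_n^{20}$, and put
$$q=q_n,\qquad v=q\xi_n\in\mathbb Z^4,\qquad w=v-q\xi,\qquad\beta=\omega(\xi,v)=q\,\omega(\xi-\xi_{n+1},\xi_n).$$
Then
$$q\le T^{1/2},\qquad|w|\ll q^{-4}\le T^{-1/5},\qquad|\beta|\ll q^{-49}\le T^{-2}.\tag{15}$$

Let $x=\Gamma(y,z)$ and $\theta_m(x)=2m\,\omega(y,v)\bmod1$ for $m\in\mathbb Z\setminus\{0\}$. Each $\theta_m$ is uniformly distributed under $\mu$. Since $v$ is integral, the group law gives, for $l\in\mathbb Z$,
$$f^{(m)}(\phi_{s+lq}x)=e(l\theta_m)\;e\big(m\beta(2ls+l^2q)\big)\;f^{(m)}\big(\phi_s(x)\exp(-lw)\big).$$
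So the contribution of $f^{(m)}$ to $u_T(x)-u_{2T}(x)$ is $\int_0^q\sum_{l\in\mathbb Z}e(l\theta_m)F_s(l)\,ds$, where
$$F_s(l)=\psi\Big(\frac{s+lq}T\Big)\,e\big(m\beta(2ls+l^2q)\big)\,f^{(m)}\big(\phi_s(x)\exp(-lw)\big).$$
As a function of real $l$, $F_s$ is supported in an interval of length $3T/q$. By (15), its $A$-th derivative is $O_A\big((|m|T^{-1/5})^A|f^{(m)}|_A\big)$. Summing by parts $A$ times bounds the contribution by
$$O_A\left(T\Big(\frac{|m|T^{-1/5}}{\operatorname{dist}(\theta_m,\mathbb Z)}\Big)^A|f^{(m)}|_A\right).$$

Outside a set of measure $O(T^{-1/20})$, we have $\operatorname{dist}(\theta_m,\mathbb Z)\ge T^{-1/10}$ for all $0<|m|\le T^{1/20}$. Taking $A=40$, these frequencies contribute $O(T^{-1})$ in total. The remaining frequencies contribute $O(T^{-1})$ everywhere, because $f$ is smooth. Thus
$$\mu\{|u_T-u_{2T}|>C/T\}\ll T^{-1/20}.$$
By the Borel–Cantelli lemma, $u_{2^k}$ converges almost everywhere.

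Every smooth time-change of this nilflow is therefore measurably trivial, and by (T2) none is weakly mixing. By §2, an open dense set of them is not smoothly trivial. ∎
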